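\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\vol}{\op{vol}}
\newcommand{\Ric}{\op{Ric}}
\newcommand{\id}{\op{id}}
\newcommand{\R}{\mathbb R}
\newcommand{\eb}{\underline B}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Non-collapsing under negative Ricci curvature]{A Kazhdan--Margulis Theorem Under Negative Ricci Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete $n$-manifold with $\Ric_M\le-\lambda<0$. We prove that $M$ contains a unit ball of definite volume in each of two cases:

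(i) $\sec_M\ge-1$.

(ii) $\Ric_M\ge-(n-1)$, and the local rewinding volumes of $M$ are bounded below.

\noindent No bound on the diameter is assumed. When $M$ has finite volume, the proportion of its $t$-thin part decays like a power of $t$. Similar estimates hold for quotients by discrete groups. In particular, a compact $M$ in (i) has at most $C(n,\lambda)\vol(M)$ isometries.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $M$ be a complete $n$-manifold with $\Ric_M\le-\lambda<0$. This paper addresses the problem of whether $M$ can be collapsed at every point. Two classical theorems exclude this under stronger hypotheses.

\begin{theorem}[Heintze--Margulis, see \cite{BGS}]
A compact $n$-manifold with $-1\le\sec<0$ has a point of injectivity radius at least $c(n)>0$.
\end{theorem}

\begin{theorem}[Kazhdan--Margulis \cite{KM}]
If $X$ is a symmetric space of non-compact type, then $\vol(X/\Gamma)\ge c(X)>0$ for every discrete group $\Gamma$ of isometries.
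\end{theorem}

The question whether negative Ricci curvature can replace negative sectional curvature in Theorem 0.1 goes back to Gromov; see \cite{Ro}. Rong \cite{Ro} obtained a volume bound that depends also on the diameter, and Cao--Cheeger--Rong \cite{CCR} treated compact manifolds with $-1\le\sec\le0$. In general the sign condition $\Ric<0$ is too weak (Example 3.3). What remains is the case $\Ric\le-\lambda$ with arbitrary diameter, which includes Einstein manifolds of negative scalar curvature and bounded sectional curvature. To our knowledge this case has been open. We settle it.

\begin{thmA}
Given $n,\lambda>0$, there are $c,\delta>0$ such that every complete $n$-manifold with
$$\sec_M\ge-1,\qquad \Ric_M\le-\lambda$$
has a point of injectivity radius at least $c$. If $\vol(M)<\infty$, then
$$\vol\{x:\op{injrad}(x)\le t\}\le c^{-1}t^\delta\vol(M),\qquad t>0.$$
\end{thmA}

The bound on sectional curvature can be much relaxed. Let $\Gamma$ be a discrete, possibly trivial, group of isometries of $M$. Call $Q=M/\Gamma$ \emph{$(c,\delta)$-thick} if some unit ball in $Q$ has volume at least $c$ and, in case $\vol(Q)<\infty$,
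$$\vol\{q\in Q:\vol(B_1(q))\le t\}\le c^{-1}t^\delta\vol(Q),\qquad t>0.$$
Following Chen--Rong--Xu \cite{CRX}, the \emph{local rewinding volume} of $B_\rho(x)$ is $\vol(B_\rho(x^*))$, where $x^*$ lies over $x$ in the Riemannian universal cover of $B_\rho(x)$.

\begin{thmB}
Given $n,\lambda,\rho,v>0$, there are $c,\delta>0$ such that every complete $n$-manifold with
$$-(n-1)\le\Ric_M\le-\lambda,\qquad \vol(B_\rho(x^*))\ge v\quad\text{for all }x\in M$$
is $(c,\delta)$-thick.
\end{thmB}

Our extension of Theorem 0.2 allows $\Gamma$ to have fixed points.

\begin{thmC}
Let $M$ be a complete $n$-manifold with $\Ric_M\le-\lambda<0$. Assume either

\noindent (C1) $\sec_M\ge-1$, or

\noindent (C2) $\Ric_M\ge-(n-1)$ and $\vol(B_1(x))\ge v>0$ for all $x\in M$.

\noindent Then $M/\Gamma$ is $(c,\delta)$-thick for every discrete group $\Gamma$ of isometries. Here $c,\delta>0$ depend only on $n,\lambda$ and, in case (C2), on $v$.
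\end{thmC}

Two consequences follow. The first is a Hurwitz type form of Bochner's theorem that a compact manifold of negative Ricci curvature has a finite isometry group.

\begin{corollary}
Let $M$ be compact with $\Ric_M\le-\lambda<0$. If its universal cover satisfies (C1) or (C2), then $|\op{Isom}(M)|\le c^{-1}\vol(M)$.
\end{corollary}

\begin{corollary}
A compact aspherical $n$-manifold with $-(n-1)\le\Ric\le-\lambda<0$ and diameter at most $d$ has volume at least $c(n,\lambda,d)>0$. For fixed $n,\lambda,d$, these manifolds fall into finitely many homotopy types.
\end{corollary}

We add some comments.

\begin{remark}
For symmetric spaces, the power law for the thin part is due to Gelander--Levit--Margulis \cite{GLM}. Earlier bounds on $|\op{Isom}(M)|$, by Katsuda \cite{Ka} and Dai--Shen--Wei \cite{DSW}, assume a lower bound on the injectivity radius.
\end{remark}

\begin{remark}
Both Ricci bounds in Theorem B are needed. For the upper bound, see Example 3.3. For the lower bound, scale down a metric of negative Ricci curvature on $T^n$, $n\ge3$ (\cite{Lo}). We do not know whether the condition on rewinding volume can be dropped, even for Einstein metrics. For Einstein $4$-manifolds, non-collapsing results based on the Gauss--Bonnet formula are in \cite{CT}.
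\end{remark}

Our method starts from the argument of \cite[Theorem 2.5, Lemma 2.6]{CRX}, which builds on \cite{Ro}. When the covers do not collapse, collapsing produces Killing fields in an equivariant limit. Under negative Ricci curvature, the volume of a torus orbit has no positive maximum. A diameter bound supplies such a maximum, and hence a contradiction.

Without a diameter bound, the local group changes from place to place, and there is no single orbit volume to maximize. We keep only those local isometries whose size is comparable to the smallest one. They converge to a lattice of commuting Killing fields (Theorem 2.3), and each sublattice has a strictly log-subharmonic orbit volume (Lemma 2.4). We then combine sublattices of all ranks into one function $F$, large on the thin part, with
$$\Delta F\le-aF+a'$$
for constants $a,a'>0$ (Theorem 3.2). The way ranks are combined is adapted from the height functions of Eskin--Margulis--Mozes \cite{EMM} and Eskin--Margulis \cite{EM}. An inequality of this kind, for a random walk, is also the basis of \cite{GLM}. The singularities of the covers are controlled by the codimension four theorem of Cheeger--Naber \cite{CN}.

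Section 1 collects the tools. Section 2 studies small isometries and their limits. Section 3 derives the main results from a local estimate, Theorem 3.1, which is proved in Section 4.

\section{Preliminaries}

We write $|xy|$ for distance and $\eb_t$ for the Euclidean $t$-ball about $0$. Unlabelled positive constants $c,C$ may change from line to line.

\subsection*{a. Rewindings}

One definition covers the three theorems.

\begin{definition}
Let $M$ be complete and let $\Gamma$ be a discrete group of isometries. The pair $(M,\Gamma)$ is \emph{$(\lambda,v)$-admissible} if $-(n-1)\le\Ric_M\le-\lambda$ and each $x\in M$ has a \emph{rewinding}. By this we mean a local isometry $\pi:(U,x^*)\to(M,x)$ with two properties.

\noindent (1.1.1) The closed $1000$-ball about $x^*$ is compact, and $\vol(B_1(x^*))\ge v$.

\noindent (1.1.2) If $z,z'\in B_{100}(x^*)$, $\gamma\in\Gamma$ and $\pi z'=\gamma\pi z$, then there is a local isometry $\alpha:B_{200}(x^*)\to U$ with $\alpha z=z'$ and $\pi\alpha=\gamma\pi$.
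\end{definition}

Let $G$ be the set of maps $\alpha$ in (1.1.2). Each is determined by its $1$-jet at one point. We only compose and invert elements that move a point of $B_{50}(x^*)$ by at most $1$. By (1.1.2), the result again extends to an element of $G$.

\begin{lemma}
In Theorems A--C, with $\Gamma$ trivial in A and B, the pair $(M,\Gamma)$ becomes $(\lambda',v')$-admissible after distances are multiplied by a factor at least $5$. The factor, $\lambda'$ and $v'$ depend only on the given constants.
\end{lemma}

\begin{proof}
In Theorem B, rescale so that $\rho>1000$, and let $U$ be the universal cover of $B_\rho(x)$. In case (C2), let $U=M$. In both cases (1.1.2) is clear, and the volume bound follows from the Bishop--Gromov inequality.

If $\sec\ge-1$ and $\Ric<0$, then $|\sec|\le n$. Rescale so that $|\sec|\le10^{-8}$. Let $U$ be the $2000$-ball in $T_xM$, with the metric pulled back by $\pi=\exp_x$. Rauch comparison gives (1.1.1). For (1.1.2), apply $\gamma\pi$ to the radial segment from $z$ to $0$, and lift the resulting path starting at $z'$. This defines $\alpha(0)$. Lifting from $\alpha(0)$ the images of all radial segments defines $\alpha$.
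\end{proof}

From now on $(M,\Gamma)$ is $(\lambda,v)$-admissible.

\begin{lemma}
Each $z\in B_2(x)$ has at least $v/\vol(B_1(x))$ preimages in $B_4(x^*)$, and at most $C(n)/\vol(B_1(x))$ preimages in $B_8(x^*)$.
\end{lemma}

\begin{proof}
Let $n_t(z)$ be the number of preimages in $B_t(x^*)$. Path lifting gives $n_t(z)\le n_{t+|zz'|}(z')$. Integrating over $B_1(x)$, we find
$$\vol(B_1(x^*))\le n_2(x)\vol(B_1(x)),\qquad n_{10}(x)\vol(B_1(x))\le\vol(B_{11}(x^*)).$$
Now use $n_4(z)\ge n_2(x)$ and $n_8(z)\le n_{10}(x)$.
\end{proof}

\subsection*{b. Manifolds of bounded Ricci curvature}

A \emph{chart of scale $t$} at $z$ is an embedding $(\eb_{100},0)\to(U,z)$ with harmonic coordinate functions, such that the matrix $(g_{ab})$ of $t^{-2}g$ has eigenvalues in $[\frac12,2]$ and $\|\partial g_{ab}\|_{W^{1,2n}}\le1$. In particular, $g_{ab}$ is bounded in $C^{1,1/2}$.

\begin{theorem}[\cite{An1,CN}]
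There is a $1$-Lipschitz function $r:B_{100}(x^*)\to(0,10^{-3}]$ such that charts of every scale $t\le r(z)$ exist at $z$, and
$$\vol(\{r<\sigma t\}\cap B_t(z))\le C(n,v)\sigma^3t^n \eqno(1.4.1)$$
whenever $|zx^*|+t\le100$ and $0<\sigma<1$.
\end{theorem}

This is the local estimate of \cite{CN} for the harmonic radius, which holds with any exponent less than $4$. If $r_0$ is half the supremum of the available scales, capped at $10^{-3}$, one may take $r(z)=\inf_{z'}(r_0(z')+|zz'|)$. Restricting charts shows that $r\ge cr_0$.

We use two tools from \cite{CC}, for $t\le50$. First, there are smooth cut-off functions equal to $1$ on $B_t(z)$ and supported in $B_{2t}(z)$, with $t|\nabla\chi|+t^2|\Delta\chi|\le C(n)$. Second, for $E,E'\subset B_t(z)$ and $f\ge0$, the segment inequality holds:
$$\int_{E\times E'}\Big(\int_{[yy']}f\Big)dy\,dy'\le C(n)\,t\,(\vol E+\vol E')\int_{B_{2t}(z)}f,$$
where $[yy']$ is a minimal geodesic.

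Let $P$ be the heat operator of $M$ at time $1$. Its kernel $p$ has mass $1$ and satisfies (\cite{LY,Da})
$$p+|\nabla p|+|\Delta p|\le \frac{Ce^{-|xy|^2/C}}{\vol(B_1(x))},\qquad C=C(n),$$
with derivatives in either variable. Put $\|\psi\|=\sup(|\psi|+|\nabla\psi|+|\Delta\psi|)$. Call $u$ \emph{$(\lambda,\eta)$-subharmonic at $x$} if
$$\int u\,\Delta\psi\ge\lambda\int\psi-\eta\|\psi\|\vol(B_1(x))\quad\text{for all }0\le\psi\in C_c^\infty(B_2(x)).$$

\begin{lemma}
Let $u$ be a Borel function with $|u(x)-u(y)|\le L(1+|xy|)$.

\noindent (1.5.1) $Pu$ is smooth, and $|Pu-u|+|\nabla Pu|+|\Delta Pu|\le C(n)L$.

\noindent (1.5.2) There are $\eta=\eta(n,\lambda)>0$ and $R=R(n,\lambda,L)$ such that if $u$ is $(\lambda,\eta)$-subharmonic at all points of $B_R(x)$, then $\Delta Pu(x)\ge\lambda/2$.
\end{lemma}

\begin{proof}
For (1.5.1), integrate $u-u(x)$ against the kernel and its derivatives, and use volume comparison.

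For (1.5.2), take a maximal $1$-separated set $\{x_a\}$. The cut-off functions give a partition of unity $\chi_a$ subordinate to $\{B_2(x_a)\}$, with $\|\chi_a\|\le C(n)$. Put $\psi_a=\chi_ap(x,\cdot)$. Then
$$\sum_a(1+|xx_a|)\|\psi_a\|\vol(B_2(x_a))\le C(n),$$
and the terms with $|xx_a|\ge R$ sum to at most $e(n,R)$, which tends to $0$ as $R\to\infty$. Since $\Delta_xp=\Delta_yp$,
$$\Delta Pu(x)=\sum_a\int(u-u(x))\Delta\psi_a\ge\lambda-C(n)\eta-(\lambda+3L)e(n,R).$$
Choose $\eta$ small and $R$ large.
\end{proof}

\subsection*{c. Covolumes of lattices}

Let $V=\R^n\oplus\op{End}(\R^n)$, with its Euclidean norm and its $O(n)$-action, and let $\nu=\dim V$. A \emph{lattice} will mean a non-zero discrete subgroup $\Lambda\subset V$, of any rank. Let $c_j(\Lambda)$ be the least covolume of a rank $j$ subgroup in its span. Set $c_0=1$, and $c_j=\infty$ if $j>\op{rank}\Lambda$. For a parameter $K\ge1$ and $1\le j\le\nu$, define
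$$h_j=\min\Big\{\frac1j\log c_j-Kj,\ \log c_1\Big\},\qquad h=\min_jh_j.$$
Thus $h_j(t\Lambda)=h_j(\Lambda)+\log t$. A linear map that changes lengths by factors in $[e^{-a},e^a]$ changes $h_j$ by at most $a$, for every $K$. Call $j$ \emph{active} for $\Lambda$ if $h_j\le h+K/(4\nu)$.

\begin{lemma}
If $j$ is active, then $h_j=\frac1j\log c_j-Kj$, and $c_j$ is attained by a unique subgroup $\Lambda_j$. Every other primitive rank $j$ subgroup has covolume at least $e^Kc_j$.
\end{lemma}

\begin{proof}
The first claim holds because $h\le h_1=\log c_1-K$. Hence $\log c_j\le jh+Kj^2+K/4$, while $\log c_k\ge kh+Kk^2$ for all $k$. Let $\Lambda_j$ attain $c_j$; it is primitive. Let $\Lambda'\ne\Lambda_j$ be primitive of rank $j$, so that $\Lambda'\cap\Lambda_j$ has rank $j-l$ with $l\ge1$. By \cite[Lemma 5.6]{EMM},
$$\op{covol}(\Lambda')\op{covol}(\Lambda_j)\ge\op{covol}(\Lambda'\cap\Lambda_j)\op{covol}(\Lambda'+\Lambda_j).$$
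The right side is at least $c_{j-l}c_{j+l}\ge e^{2jh+2Kj^2+2K}\ge e^Kc_j^2$.
\end{proof}

For active $j$, take a basis $(w_a,S_a)$ of $\Lambda_j$, with $w_a\in\R^n$, and put
$$f_j(\Lambda)=|w_1\wedge\dots\wedge w_j|/c_j\in[0,1].$$

The closed subsets of $V$ containing $0$ form a compact metrizable space under pointed Hausdorff convergence. The lattices with $c_1=1$ form a closed subspace. In such a lattice, Minkowski's theorems show that covolumes are bounded below, and that a subgroup of bounded covolume has a basis of bounded length. Hence $h_j$ is continuous on this subspace. By uniqueness of $\Lambda_j$, the function $f_j$ is continuous on the closed subset where $j$ is active. By Tietze's theorem and averaging, these functions have continuous $O(n)$-invariant extensions $\hat h_j,\hat f_j$ to all closed subsets containing $0$, with $0\le\hat f_j\le1$. We fix such extensions for each $K$.

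\section{Small Isometries, Limit Lattices and the Volume of Orbits}

For $z\in M$, let $\tau_w$ denote parallel transport along $\exp_z(tw)$, $0\le t\le1$, and set
$$J(z)=\{(w,\ \tau_w^{-1}d\gamma_z-I):\ \gamma\in\Gamma,\ |w|\le1,\ \exp_zw=\gamma z\}.$$
In an orthonormal frame this is a compact subset of $V$, in which $0$ is isolated. It depends upper semicontinuously on the frame. Let $s(z)$ be the minimum of $1$ and the norms of the non-zero elements of $J(z)$. We obtain $\Gamma$-invariant Borel functions on $M$,
$$h_j(z)=\log s(z)+\hat h_j(J(z)/s(z)),\qquad f_j(z)=\hat f_j(J(z)/s(z)).$$
Note that $|h_j-\log s|\le C_K$, where $C_K$ depends only on $n$ and $K$.

In a rewinding, let $\|\alpha\|_z$ be the infimum of $|(w,\tau_w^{-1}d\alpha_z-I)|$ over all $w$ with $|w|\le1$ and $\exp_zw=\alpha z$. By (1.1.2), for $z\in B_{50}(x^*)$ these pairs make up $J(\pi z)$ as $\alpha$ ranges over $G$. The zero pair occurs only for $\alpha=\id$.

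\subsection*{a. The size of a small isometry}

In a chart, put $\mu_z(\alpha)=|\alpha z-z|+|D\alpha(z)-I|$.

\begin{lemma}
There are $c,C>0$ depending only on $n$ such that, in any chart centered in $B_{40}(x^*)$, if $z\in\eb_1$ and $\mu_z(\alpha)\le c$, then
$$\|\alpha-\id\|_{C^{2,1/2}(\eb_1)}\le C\mu_z(\alpha).$$
\end{lemma}

\begin{proof}
An element of $G$ that sends $z$ into $\eb_3$ maps $\eb_5$ into $\eb_{20}$. Its components are harmonic, so by Schauder estimates its $C^2$-norm on $\eb_4$ is at most $C(n)$.

We may assume $\mu=\mu_z(\alpha)>0$. Since $\alpha^{k+1}=\alpha^k\alpha$, the $C^2$-bound gives inductively $\mu_z(\alpha^k)\le Ck\mu$ for $k\le m=\lfloor c'/\mu\rfloor$, where $c'=c'(n)$ is small. Therefore $|D\alpha^k-I|\le\frac12$ for $k\le m$, on a ball about $z$ of some radius $4c''(n)$. Let $|y-z|\le c''$. Then $y$ and $\alpha y$ lie in that ball. So each vector $\alpha^{k+1}y-\alpha^ky$ differs from $\alpha y-y$ by at most $\frac12|\alpha y-y|$. Summing over $k$,
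$$\frac m2|\alpha y-y|\le|\alpha^my-y|\le30.$$
Thus $|\alpha-\id|\le C\mu$ on the $c''$-ball about $z$. The components of $\alpha-\id$ are harmonic, so the required estimate holds on the $c''/2$-ball. After decreasing $c$, a bounded number of repetitions covers $\eb_1$.
\end{proof}

\begin{lemma}
There is $N=N(n,v)$ with the following property. Let $z,z'\in B_{10}(x^*)\cap\{r\ge\sigma\}$, where $0<\sigma\le\frac12$. If $\|\alpha\|_z\le\sigma^N$, then $\|\alpha\|_{z'}\le\sigma^{-N}\|\alpha\|_z$.
\end{lemma}

\begin{proof}
In a chart of scale $t$ the Christoffel symbols are bounded. Hence $\mu_y(\alpha)$ is comparable to $|w|/t+|\tau_w^{-1}d\alpha_y-I|$ whenever one of them is small, where $w$ gives a short geodesic from $y$ to $\alpha y$. By Lemma 2.1, this quantity, while small, grows by a bounded factor when $y$ moves by at most $t/2$. The same holds when $t$ changes by a bounded factor. Passing between scales $c\sigma$ and $1$ costs a factor $C/\sigma$. It thus suffices to join $z$ to $z'$ in $C|\log\sigma|$ steps of these two kinds.

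By (1.4.1) and the volume bound, each ball $B_t(z)$ with $t\le1$ contains a point where $r\ge\kappa t$, for some $\kappa(n,v)\in(0,1)$. Suppose that $y,y'\in B_{11}(x^*)$ satisfy $r\ge\kappa t$ and $|yy'|\le25t$. Apply the segment inequality to the $\kappa t/2$-balls about them and to the indicator function of $\{r<2\kappa't\}$. By (1.4.1), some minimal geodesic between these balls spends time at most $C\kappa'^3t$ in that set. For small $\kappa'(n,v)<\kappa/4$ this is less than $\kappa't$. As $r$ is $1$-Lipschitz, the geodesic stays in $\{r\ge\kappa't\}$. So $y$ and $y'$ are joined in boundedly many steps of scale $\kappa't$.

Choose points $y_k\in B_{2^{-k}}(z)$ with $r(y_k)\ge\kappa2^{-k}$, ending with $y_k=z$ as soon as $2^{-k}\le\sigma$. Choose $y_k'$ likewise for $z'$. Join consecutive points of each sequence, and join $y_0$ to $y_0'$.
\end{proof}

\subsection*{b. The limit lattice}

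Consider a sequence of $(\lambda,v)$-admissible pairs with rewindings $\pi_i:(U_i,x_i^*)\to(M_i,x_i)$. Limits in $i$, and the words ``almost all $i$'', refer to a fixed non-principal ultrafilter.

A \emph{$\sigma$-chart} is a chart of scale $\sigma/4$ centered in $B_9(x_i^*)\cap\{r\ge\sigma\}$. On its unit ball, $r\ge\sigma/2$. For fixed $\sigma$, the metrics in a sequence of $\sigma$-charts converge in $C^1$ and weakly in $W^{2,2n}$. The Ricci tensor is linear in the second derivatives, so the limit metric has $\Ric\le-\lambda$ almost everywhere. Here and below, geometric quantities refer to the unscaled metrics. For a vector field $X$, write $\mathcal J_zX=(X(z),\nabla X(z))$. We regard it as an element of $V$, using the orthonormalized coordinate frame.

\begin{theorem}
Suppose that $o_i\in B_4(x_i^*)$, $\inf_ir(o_i)>0$ and $\epsilon_i=s(\pi_io_i)\to0$. Then there is a non-zero free abelian group $\Lambda$ of finite rank with the following properties.

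\noindent (2.3.1) In each limit of $\sigma$-charts, $\Lambda\otimes\R$ is realized as a space of commuting Killing fields on $\eb_1$ with harmonic components. Each $\mathcal J_z$ is injective on this space.

\noindent (2.3.2) If $z_i\to z\in\eb_1$, then $\epsilon_i^{-1}J(\pi_iz_i)\to\mathcal J_z\Lambda$ and $\epsilon_i^{-1}s(\pi_iz_i)\to c_1(\mathcal J_z\Lambda)$.

\noindent (2.3.3) If $z,z'$ are limits of points with $r\ge\tau>0$, possibly in different charts, then $|\mathcal J_{z'}X|\le\tau^{-N}|\mathcal J_zX|$ for all $X\in\Lambda\otimes\R$.
\end{theorem}

\begin{proof}
Let $\Lambda$ consist of the sequences $\alpha_i\in G_i$ with $\|\alpha_i\|_{o_i}=O(\epsilon_i)$, two being identified if they agree for almost all $i$. It is non-trivial by the choice of $\epsilon_i$. By Lemmas 2.1 and 2.2, in any sequence of $\sigma$-charts the maps $(\alpha_i-\id)/\epsilon_i$ are bounded in $C^{2,1/2}(\eb_1)$. They converge in $C^2$ to a vector field $X$ with harmonic components. Dividing $\alpha_i^*g_i-g_i=0$ by $\epsilon_i$ shows that $X$ is Killing.

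The same bounds show that $\Lambda$ is closed under products and inverses, and that products go to sums. Let $z_i\to z$, and let $\exp_{z_i}w_i=\alpha_iz_i$ with $|w_i|=O(\epsilon_i)$. The Christoffel symbols converge uniformly, so
$$\epsilon_i^{-1}(w_i,\ \tau_{w_i}^{-1}d\alpha_i-I)\to\mathcal J_zX.$$
If $\alpha_i\ne\id$, then $\|\alpha_i\|_{o_i}\ge\epsilon_i$. By Lemma 2.2, $\|\alpha_i\|_{z_i}/\epsilon_i$ is then bounded below, independently of $\alpha_i$. Thus $\mathcal J_z$ maps $\Lambda$ isomorphically onto a lattice in $V$, and so it is injective on $\Lambda\otimes\R$.

In particular $\Lambda$ is abelian. If $(\alpha_i),(\beta_i)\in\Lambda$ give the fields $X,Y$, then
$$0=\epsilon_i^{-2}(\alpha_i\beta_i-\beta_i\alpha_i)\to DX\cdot Y-DY\cdot X.$$
This proves (2.3.1). By Lemma 2.2, every bounded sequence in $\epsilon_i^{-1}J(\pi_iz_i)$ comes from an element of $\Lambda$. Together with the lower bound above, this proves (2.3.2). Lemma 2.2 also gives (2.3.3) on $\Lambda$, hence on $\Lambda\otimes\mathbb Q$, and by continuity on $\Lambda\otimes\R$.
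\end{proof}

\subsection*{c. The volume of orbits}

Part (2.4.2) below is a logarithmic form of the calculation in \cite{Ro} and \cite[Lemma 2.6]{CRX}.

\begin{lemma}
Let $\eb_1$ carry a metric that satisfies the conditions on a chart of scale $t$. Let $X_1,\dots,X_j$, $j\le\nu$, be linearly independent commuting Killing fields with harmonic components. Assume that $|\mathcal J_{z'}X|\le C'|\mathcal J_zX|$ for all $X$ in their span and all $z,z'\in\eb_1$. Put
$$\omega=|X_1\wedge\dots\wedge X_j|,\qquad f(z)=\omega(z)/|\mathcal J_zX_1\wedge\dots\wedge\mathcal J_zX_j|.$$

\noindent (2.4.1) $\omega>0$ almost everywhere.

\noindent (2.4.2) If $\Ric\le-\lambda$, then $\Delta\log\omega\ge j\lambda$ almost everywhere.

\noindent (2.4.3) For each $\eta>0$ there is $f_*(n,t,C',\eta)>0$ with $\vol(\{f<f_*\}\cap\eb_{1/2})\le\eta$.
\end{lemma}

\begin{proof}
(2.4.1) Otherwise, after relabelling, there is a set of positive measure on which $X_1,\dots,X_k$ are independent and $X_{k+1}$ lies in their span, for some $0\le k<j$. Near a density point $z$ of this set, write $X_{k+1}=\sum_{a\le k}y_aX_a+W$ with $W$ orthogonal to $X_1,\dots,X_k$. Then $W$ and $\nabla W$ vanish at $z$. The Killing field $Y=X_{k+1}-\sum y_a(z)X_a$ vanishes at $z$, and $\nabla Y(z)$ takes values in $E=\op{span}\{X_a(z):a\le k\}$. It also annihilates $E$, because $\nabla_{X_a}Y=\nabla_YX_a=0$ at $z$. Being skew, it is zero. Hence $\mathcal J_zY=0$, so $Y=0$, a contradiction.

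(2.4.2) Let $H_{ab}=\langle X_a,X_b\rangle\in W^{2,2n}_{\rm loc}$. A constant change of basis alters $\log\omega$ by a constant, so we may compute at a point where $H=I$. The Bochner formula for Killing fields holds almost everywhere and gives
$$\Delta\log\omega=\sum_a\big(|\nabla X_a|^2-\Ric(X_a,X_a)\big)-\frac12\sum_{a,b}|\nabla H_{ab}|^2.$$
Since the fields commute, $\nabla H_{ab}=-2\nabla_{X_b}X_a$, and this vector is orthogonal to every $X_c$. Skew-symmetry of $\nabla X_a$ then yields
$$|\nabla X_a|^2\ge2\sum_b|\nabla_{X_b}X_a|^2=\frac12\sum_b|\nabla H_{ab}|^2.$$

(2.4.3) Take a sequence of counterexamples with $f_*\to0$. The function $f$ does not depend on the basis, so we may make the $\mathcal J_0X_a$ orthonormal. The fields are then uniformly bounded, and by Schauder estimates they subconverge in $C^2_{\rm loc}$. The metrics subconverge in $C^1$ and weakly in $W^{2,2n}$. The limit satisfies the hypotheses of the lemma, and the functions $f$ converge uniformly on $\eb_{1/2}$. Their limit vanishes on a set of measure at least $\eta$, contrary to (2.4.1).
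\end{proof}

\section{Proofs of Theorems A--C by Assuming Theorem 3.1}

Let $m_j(x)$ be the median of $h_j$ on $B_1(x)$, that is,
$$m_j(x)=\inf\{t:\vol(\{h_j\le t\}\cap B_1(x))\ge\tfrac12\vol(B_1(x))\},$$
and let $m=\min_jm_j$. These are $\Gamma$-invariant Borel functions, and $m_j\le m+2C_K$.

By (1.4.1), Lemma 1.3 and volume comparison, we can fix $\sigma_0(n,v)>0$ so that the set
$$E_x=\pi(B_4(x^*)\cap\{r\ge\sigma_0\})$$
fills more than three quarters of $B_1(y)$ whenever $|xy|\le1$. For such $y$,
$$\inf_{E_x}h_j\le m_j(y)\le\sup_{E_x}h_j. \eqno(3.0)$$

In the next theorem it is essential that $C_0$, $A$ and $B$ do not depend on $K$. All constants may depend on $n,\lambda,v$.

\begin{theorem}
(3.1.1) There is $C_0$ such that for each $K$ there is $D$ with the following property. If $m(x)\le-D$ and $|xy|\le1$, then $|m_j(x)-m_j(y)|\le C_0$ for all $j$.

\noindent (3.1.2) Given $\eta>0$ and $L\ge1$, there are $A,B,K_0>0$ such that for each $K\ge K_0$ there is $D$ with the following property. Suppose that $m(x)\le-D$ and $m_j(x)\le m(x)+K/(8\nu)$. Let $b$ be a smooth function on $B_{10}(x)$ with $\|b-m_j(x)\|\le L$. Then
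$$u=\min\Big\{b+B,\ \frac1{2j}\log\big(e^{2jh_j}f_j^2+e^{2j(b-A)}\big)\Big\} \eqno(3.1.3)$$
is $(\lambda,\eta)$-subharmonic at $x$.
\end{theorem}

\subsection*{a. A function that controls the thin part}

\begin{theorem}
There are positive constants $a,a',c,C,\delta$, depending only on $n,\lambda,v$, and a smooth $\Gamma$-invariant function $F>0$ on $M$ such that
$$\Delta F\le-aF+a',\qquad|\nabla F|+|\Delta F|\le CF, \eqno(3.2.1)$$
and, if $q$ is the image of $x$ in $Q=M/\Gamma$,
$$F(x)\ge c\,\vol(B_5(q))^{-\delta}. \eqno(3.2.2)$$
\end{theorem}

\begin{proof}
We will choose $K$ last, and then take $D$ so that both parts of Theorem 3.1 hold. Put $\tilde m_j=\min\{m_j,-D\}$. By (3.1.1), $|\tilde m_j(x)-\tilde m_j(y)|\le C_0(1+|xy|)$ on all of $M$. By (1.5.1), $b_j=P\tilde m_j$ satisfies $\|b_j-\tilde m_j(x)\|\le L$ on each $B_{10}(x)$, with $L\ge1$ independent of $K$ and $D$.

Take $\eta$ from (1.5.2), and then $A,B,K_0$ from (3.1.2). Define $u_j$ on $M$ by (3.1.3) with $b=b_j$, and put $\bar u_j=Pu_j$. Since $b_j-A\le u_j\le b_j+B$, (1.5.1) gives
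$$|\bar u_j-\tilde m_j|+|\nabla\bar u_j|+|\Delta\bar u_j|\le C_1.$$
Let $R$ be the radius in (1.5.2) for the functions $u_j$. Both $C_1$ and $R$ are independent of $K$ and $D$. Define
$$F=\sum_{j=1}^\nu e^{-\beta\bar u_j},\qquad\beta=\frac\lambda{4C_1^2}.$$
The second inequality in (3.2.1) is immediate.

Assume $K\ge K_0$ and $K\ge32\nu C_0(R+1)$. Consider a point $x$ with
$$m(x)\le-D-2C_K-C_0(R+1). \eqno(3.2.3)$$
Iterating (3.1.1), we see that on $B_R(x)$ each $m_j$ equals $\tilde m_j$ and differs from $m_j(x)$ by at most $C_0(R+1)$. There are two cases for $j$.

If $m_j(x)\le m(x)+K/(16\nu)$, then (3.1.2) applies at every point of $B_R(x)$. By (1.5.2), $\Delta\bar u_j(x)\ge\lambda/2$. Hence at $x$,
$$\Delta e^{-\beta\bar u_j}\le\Big(-\frac{\beta\lambda}2+\beta^2C_1^2\Big)e^{-\beta\bar u_j}=-\frac{\beta\lambda}4e^{-\beta\bar u_j}.$$
Otherwise, comparison with an index that attains $m(x)$ gives
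$$e^{-\beta\bar u_j(x)}\le e^{2\beta C_1-\beta K/(16\nu)}F(x).$$
Adding over $j$, we get $\Delta F\le(-\beta\lambda/4+Ce^{-\beta K/(16\nu)})F$ at $x$, with $C$ independent of $K$. Now fix $K$ so large that $\Delta F(x)\le-aF(x)$, where $a=\beta\lambda/8$. At points where (3.2.3) fails, $F$ and $\Delta F$ are uniformly bounded. This proves (3.2.1).

For (3.2.2), use (3.0) to find $o\in B_4(x^*)$ with $r(o)\ge\sigma_0$ and $s:=s(\pi o)\ge ce^{m(x)}$. In a chart of scale $\sigma_0$ at $o$, consider the $\alpha\in G$ with $\alpha(0)\in\eb_1$. Their jets $(\alpha(0),D\alpha(0))$ lie in a bounded subset of $V$. They are $cs$-separated, because these maps are bounded in $C^2$ and $\|\alpha^{-1}\alpha'\|_o\ge s$ for $\alpha\ne\alpha'$. So there are at most $Cs^{-\nu}$ of them. By (1.1.2), the map $B_{\sigma_0/4}(o)\to Q$ has multiplicity at most $Cs^{-\nu}$. Therefore
$$\vol(B_5(q))\ge cs^\nu\ge ce^{\nu m(x)}.$$
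Since $F\ge ce^{-\beta m}$, (3.2.2) holds with $\delta=\beta/\nu$.
\end{proof}

\subsection*{b. Proofs of the main results}

\begin{proof}[Proofs of Theorems B and C]
Rescale as in Lemma 1.2. A ball of radius $5$ then lies in a unit ball of the original metric, so it suffices to estimate $\vol(B_5(q))$.

By the Omori--Yau principle \cite{Ya}, there are points $x_k$ with $F(x_k)\to\inf F$ and $\liminf\Delta F(x_k)\ge0$. Thus $\inf F\le a'/a$, and (3.2.2) gives a ball of definite volume.

Assume now that $\vol(Q)<\infty$, and put $F_k=F/(1+F/k)$. By (3.2.1), $\nabla F_k$ and $\Delta F_k$ are bounded. Integration against cut-off functions of the distance on $Q$ gives $\int_Q\Delta F_k=0$. By concavity, $\Delta F_k\le(1+F/k)^{-2}(a'-aF)$. Letting $k\to\infty$, monotone convergence yields
$$a\int_QF\le a'\vol(Q).$$
By (3.2.2), $F\ge ct^{-\delta}$ wherever $\vol(B_5(q))\le t$. Chebyshev's inequality finishes the proof.
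\end{proof}

\begin{proof}[Proof of Theorem A]
Since $|\sec_M|\le n$, we have $\op{injrad}(x)\ge c(n)\vol(B_1(x))$ by \cite{CGT}. Apply case (C1) with $\Gamma$ trivial.
\end{proof}

\begin{proof}[Proof of Corollary 0.3]
By Bochner's theorem, $\op{Isom}(M)$ is finite. The lifts of its elements to the universal cover $\tilde M$ form a discrete group $\Gamma$, and $\vol(\tilde M/\Gamma)=\vol(M)/|\op{Isom}(M)|$. Apply Theorem C.
\end{proof}

\begin{proof}[Proof of Corollary 0.4]
By \cite{Gu}, the universal cover of a compact aspherical $n$-manifold contains a unit ball of volume at least $c(n)$. The diameter bound and volume comparison give (C2) on the cover, with $v=v(n,d)$. Theorem C bounds $\vol(M)$ below. By \cite{An2}, lower bounds on Ricci curvature and volume, with an upper bound on diameter, allow only finitely many fundamental groups. These determine the homotopy types.
\end{proof}

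\begin{example}
We construct compact $3$-manifolds with bounded curvature, $\Ric<0$ and volume tending to $0$. No novelty is claimed for this example; compare \cite{Ro}.

Let $\Sigma$ be a finite area hyperbolic surface with one cusp $dt^2+e^{-2t}d\theta_1^2$, where $t\ge0$ and $\theta_1\in\R/\mathbb Z$. Choose $\phi(t)$ equal to $e^t$ for $t\ge2$, such that $e^{-t}\phi'$ and its derivative are positive on $[0,2)$. Take a regularized maximum with a nearly constant strictly subharmonic function. This changes $\phi$ only where $t<1$, and extends it to $\Sigma$ with $\Delta\phi>0$ off $\{t\ge2\}$.

Let $\chi(t)$ be smooth and non-decreasing, zero exactly for $t\le1$, and equal to $1$ for $t\ge4$. Replace $e^{-t}$ in the cusp by $a=e^{-t}+\epsilon\chi$. Then $\Delta\phi>0$ everywhere, because $(a\phi')'>0$ for $t>1$. On $\Sigma\times\R/\mathbb Z$, add the term $b^2d\theta_2^2$ with $b=\epsilon(1+\epsilon\phi)$.

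The Ricci curvature along the new circle is $-\Delta b/b<0$. Off $\{t\ge4\}$, the other two eigenvalues are $-1+O(\epsilon)$. For $t\ge4$ put $y=t+\log\epsilon$, so that $a=\epsilon(1+e^{-y})$ and $b=\epsilon(1+e^y)$. There the curvature is bounded, and the Ricci eigenvalues
$$-\frac{a''}a-\frac{b''}b,\qquad-\frac{(a'b)'}{ab},\qquad-\frac{(ab')'}{ab}$$
are negative. Glue two copies of $\{y\le0\}$, interchanging $\theta_1$ and $\theta_2$. The result is smooth and has volume $O(\epsilon)$.
\end{example}

\section{Proof of Theorem 3.1}

Both parts are proved by contradiction, with $K$ fixed. Consider a sequence of admissible pairs and points $x_i$ with $m(x_i)\to-\infty$. We use the same letter for a function on $M_i$ and for its pull-back to $U_i$.

By (3.0), there are $o_i\in B_4(x_i^*)$ with $r(o_i)\ge\sigma_0$ and $\epsilon_i=s(o_i)\to0$. So Theorem 2.3 applies. By (2.3.2), in every sequence of $\sigma$-charts,
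$$h_k(z)-\log\epsilon_i\to h_k(\mathcal J_z\Lambda) \eqno(4.1)$$
locally uniformly on $\eb_1$, for all $k$. Likewise $f_j(z)\to f_j(\mathcal J_z\Lambda)$, provided $j$ is active for all these lattices.

Fix $\tau\le\sigma_0$. Given two sequences of points in $B_9(x_i^*)\cap\{r\ge\tau\}$, center $\tau$-charts at them and apply (2.3.3) and (4.1). It follows that, for almost all $i$, each $h_k$ oscillates on this set by at most
$$\ell(\tau):=N|\log\tau|+1.$$
In view of (3.0), this proves (3.1.1) with $C_0=\ell(\sigma_0)$. It also gives, for almost all $i$,
$$|h_k-m_k(x_i)|\le\ell(\tau)\quad\text{on }B_9(x_i^*)\cap\{r\ge\tau\}. \eqno(4.2)$$

We turn to (3.1.2). In the rest of the proof, $C$ depends only on $n$ and $v$.

\subsection*{a. Choice of the constants}

Let $\eta'\in(0,1)$ be small in terms of $n,v,L,\eta$. By (1.4.1), choose $\sigma_1\le\sigma_0$ so that $B_9(x^*)\cap\{r<\sigma_1\}$ always has volume at most $\eta'$. The set $B_8(x^*)\cap\{r\ge\sigma_1\}$ is covered by the balls $\eb_{1/2}$ of at most $n_1(n,v,\sigma_1)$ $\sigma_1$-charts. Take $f_*\le1$ from (2.4.3), for scale $\sigma_1/4$, constant $C'=(2/\sigma_1)^N$ and error $\eta'/n_1$. Choose $A>0$ with
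$$e^{2(L+\ell(\sigma_1)-A)}\le\eta'(f_*/2)^2. \eqno(4.3)$$
Since $\ell$ grows only logarithmically, we can next choose $\sigma\le\sigma_1$ so that
$$(A+B+L)\sigma\le\eta',\qquad\text{where }B=L+\ell(\sigma/2)+1. \eqno(4.4)$$
Finally, put $K_0=16\nu\,\ell(\sigma/2)$.

Suppose that (3.1.2) fails for some $K\ge K_0$. We get a sequence as above, a fixed index $j$, functions $b_i,u_i$, and test functions $\psi_i\ge0$ with $\|\psi_i\|=1$, such that
$$\int_{M_i}(u_i\Delta\psi_i-\lambda\psi_i)<-\eta\vol(B_1(x_i)). \eqno(4.5)$$

\subsection*{b. The inequality in a chart}

Consider a sequence of $\sigma$-charts or of $\sigma_1$-charts. By (4.2) and the choice of $K_0$, the index $j$ is active for $\mathcal J_z\Lambda$ at every $z\in\eb_1$. By the gap in Lemma 1.6, the corresponding rank $j$ subgroup of $\Lambda$ is locally constant in $z$, hence constant. Let $X_1,\dots,X_j$ be a basis of it, and let $\omega$ and $f$ be as in Lemma 2.4. Then, locally uniformly,
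$$f_j\to f,\qquad e^{2j(h_j-m_j(x_i))}f_j^2\to\kappa\omega^2$$
for some constant $\kappa>0$.

By (4.2) and the choice of $B$, the minimum in (3.1.3) is attained by its second term on $\eb_1$. By elliptic estimates, $b_i-m_j(x_i)$ converges in $C^1_{\rm loc}$ and weakly in $W^{2,2n}_{\rm loc}$ to a function $b_\infty$ with $|\Delta b_\infty|\le L$. Therefore $\tilde u_i=u_i-m_j(x_i)$ converges locally uniformly to
$$u_\infty=\frac1{2j}\log\big(\kappa\omega^2+e^{2j(b_\infty-A)}\big)\in W^{2,2n}_{\rm loc}.$$
The weights
$$\theta_i=\frac{e^{2j(b_i-A)}}{e^{2jh_j}f_j^2+e^{2j(b_i-A)}}\in[0,1]$$
also converge locally uniformly, say to $\theta$. The function $(y,y')\mapsto\log(e^y+e^{y'})$ is convex. So (2.4.1) and (2.4.2) give, almost everywhere,
$$\Delta u_\infty\ge\frac{1-\theta}j\Delta\log\omega+\theta\Delta b_\infty\ge\lambda-(\lambda+L)\theta. \eqno(4.6)$$
As $u_\infty\in W^{2,2n}_{\rm loc}$, this also holds weakly.

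By (4.2) and (4.3), $\theta_i\le\eta'$ at the points of $B_8(x_i^*)$ where $r\ge\sigma_1$ and $f_j\ge f_*/2$. By the choices of $\sigma_1$ and $f_*$, the remaining points have volume at most $2\eta'$ in the limit. Hence
$$\lim_i\int_{B_8(x_i^*)}\theta_i\le C\eta'. \eqno(4.7)$$

\subsection*{c. Integration over the rewinding}

Let $\chi_i$ be a cut-off function equal to $1$ on $B_4(x_i^*)$ and supported in $B_8(x_i^*)$. Let $\pi_{i*}$ denote summation over the fibers of $\pi_i$. It commutes with $\Delta$ on compactly supported functions. Put
$$\tilde\psi_i=\chi_i\cdot\Big(\frac{\psi_i}{\vol(B_1(x_i))\,\pi_{i*}\chi_i}\Big)\circ\pi_i.$$
Then $\pi_{i*}\tilde\psi_i=\psi_i/\vol(B_1(x_i))$, and Lemma 1.3 gives $\|\tilde\psi_i\|\le C$. So (4.5) becomes
$$\int_{U_i}(\tilde u_i\Delta\tilde\psi_i-\lambda\tilde\psi_i)<-\eta. \eqno(4.8)$$

Cover $B_8(x_i^*)\cap\{r\ge\sigma\}$ by the balls $\eb_{1/4}$ of $\sigma$-charts centered at a maximal $\sigma/100$-separated set. The number of charts is bounded independently of $i$, and their unit balls overlap at most $C$ times. In the $a$-th chart, let $\xi_a$ be a fixed bump function with values in $[0,1]$, equal to $1$ on $\eb_{1/4}$ and supported in $\eb_{1/2}$. Put
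$$\zeta_a=\xi_a\prod_{a'<a}(1-\xi_{a'}),\qquad\zeta=\sum_a\zeta_a=1-\prod_a(1-\xi_a).$$

The function $(1-\zeta)\tilde\psi_i$ is supported in $\{r<\sigma\}$, and its Laplacian is bounded by $C\sigma^{-2}$. Also $|\tilde u_i|\le A+B+L$. By (1.4.1) and (4.4), its contribution to (4.8) is in absolute value at most
$$C(A+B+L)\,\sigma^{-2}\sigma^3\le C\eta'.$$

Each $\zeta_a\tilde\psi_i$ is non-negative, is supported in one chart, and has Laplacian bounded independently of $i$. It therefore converges in $C^1$ and weakly in $W^{2,2n}$. Test (4.6) against these limits, sum over $a$, and use (4.7). This gives
$$\lim_i\int_{U_i}\big(\tilde u_i\Delta(\zeta\tilde\psi_i)-\lambda\zeta\tilde\psi_i\big)\ge-(\lambda+L)\lim_i\int_{U_i}\theta_i\zeta\tilde\psi_i\ge-C(\lambda+L)\eta'.$$
Since $\lambda\le n-1$, the limit of the left side of (4.8) is at least $-C(n+L)\eta'$. Choosing $\eta'$ at the outset with $C(n+L)\eta'<\eta$, we reach a contradiction. \qed

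\end{document}
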